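\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{prob}{Problem}[section]
\newtheorem{examp}{Example}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IS}{\mathbb S}
\newcommand{\IB}{\mathbb B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Extension of quasiconformal groups]{On the extension of quasiconformal groups to the unit ball}
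\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Quasiconformal group, extension problem, hyperbolic Poisson kernel, Lipschitz continuity.}

\begin{abstract}
We study the question whether a uniformly quasiconformal group of the sphere $\IS^n$ extends to such a group of the ball $\IB^{n+1}$. By averaging hyperbolic Poisson kernels over the group, we prove that it does, for every $n\ge2$, if the dilatation is less than a constant $K(n)>1$. The extended group then consists of isometries of a metric of curvature close to $-1$, and each element keeps the modulus of continuity of its boundary values. Without a bound on the dilatation the answer is negative: for $n\ge5$ and $n\equiv0,1\pmod4$, we construct an infinite dihedral quasiconformal group of $\IS^n$ which does not extend even as a convergence group.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec-1}

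For $n\ge2$, let $\IB=\IB^{n+1}$ be the open unit ball of $\IR^{n+1}$, and let $\sigma$ be the normalized surface measure on $\IS^n=\partial\IB$. We write $g_h=4|dx|^2/(1-|x|^2)^2$ for the hyperbolic metric, $d_h$ for its distance, and $\cM$ for the group of M\"obius transformations of $\IB$.

A homeomorphism $f$ of $\IS^n$, of either orientation, is {\it $K$-quasiconformal} if it belongs to $W^{1,n}$ and
$$\|Df\|^n/K\le J_f\le K\,l(Df)^n\quad\text{a.e.}$$
Here $J_f$ is the absolute value of the Jacobian, and $\|Df\|$ and $l(Df)$ are the largest and smallest singular values. A group $\Gamma$ of such mappings, all with the same $K$, is a {\it $K$-quasiconformal group}. It need not be discrete.

\begin{defn}
An {\it extension} of $\Gamma$ is a homomorphism $f\mapsto\hat f$ from $\Gamma$ to the homeomorphism group of $\overline{\IB}$ such that $\hat f|_{\IS^n}=f$. It is {\it quasiconformal} if there is one constant $K'$ such that every $\hat f$ is $K'$-quasiconformal in $\IB$.
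\end{defn}

For M\"obius groups, the Poincar\'e extension is an example. The following problem goes back to the work of Tukia and of Gehring and Martin in the 1980s (cf. \cite{GM,Ma2,Tu2}).

\begin{prob}\label{prob}
Does every quasiconformal group of $\IS^n$ have a quasiconformal extension?
\end{prob}

In \cite{TV2}, Tukia and V\"ais\"al\"a proved that a single quasiconformal mapping always extends. Their construction does not respect composition. Neither does the conformally natural one of Douady and Earle \cite{DE}, and Epstein and Markovi\'c \cite{EM} showed that the group of all quasisymmetric mappings of the circle has no extension by quasiconformal mappings.

For $n=2$, Sullivan \cite{Su2} and Tukia \cite{Tu0} proved that every quasiconformal group is quasiconformally conjugate to a M\"obius group, so the answer is positive. Markovi\'c \cite{Mk} obtained the analogue on the circle. For $n\ge3$ such a conjugacy need not exist \cite{FS,Ma1,Tu1}, even if $K$ is close to $1$ \cite{Mc}. Groups of small dilatation which are assumed to act on a ball were studied by Bonfert-Taylor and Martin \cite{BM}. See \cite{Fr} for the relation between a topological version of Problem \ref{prob} and four-dimensional surgery. To our knowledge, no counterexample to Problem \ref{prob} was known, and for $n\ge3$ no positive answer was known even for $K$ close to $1$.

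\subsection{Main results}
Our first result shows that groups of small dilatation always extend, and that they become isometry groups.

\begin{thm}\label{thm-1}
Let $n\ge2$ and $0<\varepsilon<1$. There is $K=K(n,\varepsilon)>1$ such that every $K$-quasiconformal group $\Gamma$ of $\IS^n$ has an extension by smooth diffeomorphisms of $\IB$ with the following properties.
\begin{enumerate}
\item All $\hat f$ preserve a smooth Riemannian metric $g$ which satisfies $(1+\varepsilon)^{-1}g_h\le g\le(1+\varepsilon)g_h$ and has sectional curvature in $[-1-\varepsilon,-1+\varepsilon]$.
\item Each $\hat f$ is $(1+\varepsilon)$-bi-Lipschitz with respect to $d_h$. In particular, the extension is quasiconformal with $K'=(1+\varepsilon)^{2n}$.
\item If $f\in\Gamma$ is a M\"obius transformation, then $\hat f$ is its Poincar\'e extension.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor-1}
For $n\ge2$, every compact $K(n,\frac12)$-quasiconformal group of $\IS^n$ is topologically conjugate to a subgroup of $O(n+1)$.
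\end{cor}

Our second result answers Problem \ref{prob} in the negative. It shows that the restriction on $K$ in Theorem \ref{thm-1} cannot be dropped.

\begin{thm}\label{thm-2}
Suppose $n\ge5$ and $n\equiv0$ or $1\pmod4$. Then there is a discrete quasiconformal group of $\IS^n$, isomorphic to $\IZ_2*\IZ_2$, which has no quasiconformal extension.
\end{thm}

\begin{rem}
For $n\ge3$ the metric $g$ cannot always have constant curvature, since $\Gamma$ would then be quasiconformally conjugate to a M\"obius group, contrary to \cite{Mc}. The constant $K(n,\varepsilon)$ comes from a compactness argument and is not explicit. We do not decide whether groups of large dilatation extend when $n=4$ or when $n\ge3$ and $n\equiv2,3\pmod4$.
\end{rem}

\subsection{$\omega$-Lipschitz continuity}
By a {\it majorant} we mean a continuous increasing function $\omega$ on $[0,\infty)$ such that $\omega(0)=0$ and $\omega(t)/t$ does not increase. In \cite{CHRW}, Chen, Huang, Rasila and Wang showed that, in balls of dimension at least three, the Poisson integral of the hyperbolic Laplacian takes Lipschitz boundary data to Lipschitz mappings. Their work exploits two features of the hyperbolic Poisson kernel. It is M\"obius covariant, so that a statement at the origin can be moved to any point. It also decays fast enough to have a finite first moment on the scale $1-|x|$.

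The same kernel appears in the proof of Theorem \ref{thm-1}. Its covariance shows that the family of all Poisson kernels is almost invariant under $\Gamma$, uniformly over the ball. We perturb this family to an invariant one, which defines $\hat f$. We then dominate $\hat f$ by a Poisson integral of $f$, and the second feature gives the following.

\begin{thm}\label{thm-3}
The extension in Theorem \ref{thm-1} has this further property. If $f\in\Gamma$, $\omega$ is a majorant and $|f(\xi)-f(\eta)|\le\omega(|\xi-\eta|)$ on $\IS^n$, then
$$|\hat f(x)-\hat f(y)|\le C(n)\,\omega(|x-y|)\quad\text{for all }x,y\in\overline\IB.$$
In particular, bi-Lipschitz elements of $\Gamma$ have bi-Lipschitz extensions.
\end{thm}

Three further ideas are borrowed. The embedding of $\IB$ in $L^2$ by square roots of Poisson kernels is that of Besson, Courtois and Gallot \cite{BCG}. The equation of the invariant submanifold is adapted from Weinstein's averaging for compact groups \cite{We}. Theorem \ref{thm-2} rests on Cappell's manifolds which are not connected sums \cite{Ca}; the same obstruction was used by Connolly, Davis and Khan \cite{CDK} to classify involutions of tori.

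The rest of the paper is arranged as follows. Section \ref{sec-2} collects facts about quasiconformal mappings and the Poisson kernel. Section \ref{sec-3} proves the almost invariance, and Section \ref{sec-4} constructs the invariant family. Theorems \ref{thm-1} and \ref{thm-3} and Corollary \ref{cor-1} are proved in Section \ref{sec-5}. Section \ref{sec-6} contains the example for Theorem \ref{thm-2}.

\section{Preliminaries}\label{sec-2}

Throughout, $C$ denotes a constant which depends only on $n$ and, in bounds for derivatives, on their order.

\subsection{Quasiconformal mappings}
Quasiconformal mappings preserve null sets and satisfy the change of variables formula. Inversion and composition with M\"obius transformations do not change $K$. We also need the following compactness theorem.

\begin{Thm}[cf. \cite{GM,Va}]\label{Thm-A}
Let $f_j$ be $K_j$-quasiconformal self-mappings of $\IS^m$, where $m\ge2$ and $K_j\to K<\infty$. Along a subsequence, either $f_j$ converges uniformly to a $K$-quasiconformal homeomorphism, or $f_j$ converges to a constant locally uniformly outside one point. Every $1$-quasiconformal self-mapping of $\IS^m$ is a M\"obius transformation.
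\end{Thm}

It follows that the closure of a $K$-quasiconformal group in the homeomorphism group of $\IS^n$ is again $K$-quasiconformal, and that it is locally compact and second countable.

\subsection{The hyperbolic Poisson kernel}
For $x\in\IB$ and $\xi\in\IS^n$, put
$$P_h(x,\xi)=\left(\frac{1-|x|^2}{|x-\xi|^2}\right)^n,\qquad d\sigma_x=P_h(x,\cdot)\,d\sigma,\qquad P_h[\phi](x)=\int_{\IS^n}\phi\,d\sigma_x.$$
Each $\sigma_x$ is a probability measure. If $\phi$ is continuous, then $P_h[\phi]$ extends continuously to $\overline\IB$ with boundary values $\phi$. For $A\in\cM$ we have
\begin{equation}\label{eq-jac}
J_{A^{-1}}=P_h(A(0),\cdot)\quad\text{on }\IS^n.
\end{equation}

The next estimate is of the type proved in \cite[Section 4]{CHRW}, and we use the same splitting of the sphere. It is false for the Euclidean Poisson kernel.

\begin{lem}\label{lem-moment}
If $\omega$ is a majorant, $\xi\in\IS^n$ and $0\le r<1$, then
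$$\int_{\IS^n}\omega(|\eta-\xi|)\,d\sigma_{r\xi}(\eta)\le C\omega(1-r).$$
\end{lem}
\begin{proof}
Let $t=1-r$. The set where $|\eta-\xi|\le t$ contributes at most $\omega(t)$. Elsewhere, $\omega(|\eta-\xi|)\le\omega(t)|\eta-\xi|/t$. Also $|\eta-\xi|\le2|\eta-r\xi|$, so $P_h(r\xi,\eta)\le Ct^n|\eta-\xi|^{-2n}$. Hence the remaining part is at most
$$C\omega(t)\,t^{n-1}\int_t^2s^{-n}\,ds\le C\omega(t),$$
because $n\ge2$.
\end{proof}

\begin{lem}\label{lem-spread}
There is $c=c(n)>0$ such that for all $y\in\IB$ and $\zeta\in\IS^n$,
$$\sigma_y\big(\{\eta:\ |\eta-\zeta|\ge c|y-\zeta|\}\big)\ge\tfrac12.$$
\end{lem}
\begin{proof}
Let $c\le\frac12$. If $|\eta-\zeta|<c|y-\zeta|$, then $|\eta-y|\ge|y-\zeta|/2$. Since $1-|y|^2\le2|y-\zeta|$, we get $P_h(y,\eta)\le8^n|y-\zeta|^{-n}$. Thus these points $\eta$ have $\sigma_y$-measure at most $Cc^n$, and it suffices to take $c$ small.
\end{proof}

\subsection{The action on $L^2$}
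Let $\cH$ be the real Hilbert space $L^2(\IS^n,\sigma)$, and let $\one$ be the constant function. For quasiconformal $f$, the formula
$$U_fz=(z\circ f^{-1})\,J_{f^{-1}}^{1/2}$$
defines a linear isometry of $\cH$, and $U_{f\circ k}=U_fU_k$. On a closed quasiconformal group, $f\mapsto U_fz$ is continuous for each $z$. Indeed, this holds for any continuous action of a second countable locally compact group on $\IS^n$ which preserves null sets \cite[Proposition A.6.1]{BHV}.

\begin{lem}\label{lem-compact}
If $\Gamma$ is a closed quasiconformal group, then the set $\Gamma_1=\{f\in\Gamma:\|U_f\one-\one\|\le1\}$ is compact.
\end{lem}
\begin{proof}
This set is closed, and its elements satisfy $\int J_{f^{-1}}^{1/2}d\sigma\ge\frac12$. Suppose that $f_j^{-1}$ tends to a constant locally uniformly outside a point $b$. For every cap $E$ centered at $b$, the Cauchy--Schwarz inequality gives
$$\int_{\IS^n}J_{f_j^{-1}}^{1/2}\,d\sigma\le\sigma(E)^{1/2}+\sigma\big(f_j^{-1}(\IS^n\setminus E)\big)^{1/2}\longrightarrow\sigma(E)^{1/2}.$$
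So this cannot happen in $\Gamma_1$, and Theorem \ref{Thm-A} applies.
\end{proof}

Define the smooth mapping
$$\Phi\colon\IB\to\cH,\qquad\Phi(x)=P_h(x,\cdot)^{1/2},$$
and put $\Sigma_0=\Phi(\IB)$. Then $\|\Phi(x)\|=1$ and $\Phi(0)=\one$. By \eqref{eq-jac}, $\Phi(A(0))=U_A\one$, and therefore
\begin{equation}\label{eq-cov}
U_A\Phi(x)=\Phi(A(x))\qquad(A\in\cM).
\end{equation}
The derivative of $\Phi$ at $0$ sends $v$ to the function $n\langle v,\xi\rangle$. Together with \eqref{eq-cov}, this shows that the metric induced by $\Phi$ is
\begin{equation}\label{eq-kappa}
\Phi^*\langle\cdot,\cdot\rangle=\kappa\,g_h,\qquad\kappa=\frac{n^2}{4(n+1)}.
\end{equation}

\section{Almost invariance of the Poisson kernels}\label{sec-3}

In this section we show that $U_f\Sigma_0$ is uniformly close to $\Sigma_0$ when the dilatation of $f$ is close to $1$. The precise statement is Lemma \ref{lem-close}. We begin with the nearest point projection onto $\Sigma_0$. Write
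$$\cO_t=\{z:\|z-\one\|<t\},\qquad\cU_t=\{z:\dist(z,\Sigma_0)<t\}=\bigcup_{A\in\cM}U_A\cO_t.$$
By \eqref{eq-kappa}, the function $\langle\one,\Phi(y)\rangle=1-\frac12\|\Phi(y)-\one\|^2$ has Euclidean Hessian $-4\kappa I$ at $y=0$. Fix $r_0\in(0,\frac13]$ such that its Hessian is at most $-2\kappa I$ on $D=\{|y|\le r_0\}$. Note that $d_h(0,y)<1$ on $D$.

\begin{lem}\label{lem-tube}
There is $\rho=\rho(n)\in(0,1)$ such that each $z\in\cU_\rho$ has a unique nearest point $\Phi(p(z))$ in $\Sigma_0$. Moreover:
\begin{enumerate}
\item $p$ is smooth, and $p(U_Az)=A(p(z))$ for $A\in\cM$;
\item for $z\in\cO_\rho$, the function $\langle z,\Phi(\cdot)\rangle$ has Hessian at most $-\kappa I$ on $D$, and $p(z)$ is its only critical point in $D$;
\item every derivative of $p$ is bounded on $\cO_\rho$;
\item if $v$ is normal to $\Sigma_0$ at $\Phi(x)$ and $\|v\|<\rho$, then $p(\Phi(x)+v)=x$.
\end{enumerate}
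\end{lem}
\begin{proof}
Nearest points correspond to maxima of $\langle z,\Phi(\cdot)\rangle$. The function $\langle\one,\Phi(y)\rangle$ is less than $1$ for $y\ne0$, and it tends to $0$ as $|y|\to1$ because $\sigma_y$ concentrates on small caps. Hence, for small $\rho$, it is at most $1-3\rho$ when $|y|\ge r_0/2$. For $z\in\cO_\rho$, the maximum of $\langle z,\Phi(\cdot)\rangle$ is therefore attained, and only in $\{|y|<r_0/2\}$.

After decreasing $\rho$, the Hessian bound in (2) holds. This gives uniqueness, (2), and (4) for $x=0$. The implicit function theorem, applied to $\nabla_y\langle z,\Phi(y)\rangle=0$, gives smoothness and (3). The rest follows from \eqref{eq-cov}.
\end{proof}

On $\cU_\rho$, let $\Pi=\Phi\circ p$, and let $N(z)$ be the orthogonal projection of $\cH$ onto the normal space of $\Sigma_0$ at $\Pi(z)$. Thus
\begin{equation}\label{eq-N}
N(z)=I-\sum_{i=1}^{n+1}u_i\otimes u_i,\qquad u_i=\frac{\partial_i\Phi(p(z))}{\|\partial_i\Phi(p(z))\|}.
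\end{equation}
Both $\Pi$ and $N$ are equivariant under $\cM$. So each of their derivatives is bounded on all of $\cU_\rho$. For quasiconformal $f$, the corresponding objects for $U_f\Sigma_0$ are
$$\Pi_f(z)=U_f\Pi(U_f^{-1}z),\qquad N_f(z)=U_fN(U_f^{-1}z)U_f^{-1}.$$

\begin{lem}\label{lem-mob}
For every $\delta_1>0$ there is $K>1$ with the following property. For each $K$-quasiconformal $f$ there is $A\in\cM$ such that
$$\|U_{f\circ A}\Phi-\Phi\|_{C^3(D)}<\delta_1.$$
\end{lem}
\begin{proof}
Otherwise the assertion fails for some $K_j$-quasiconformal $f_j$ with $K_j\to1$. Choose $A_j\in\cM$ so that $f_j\circ A_j$ fixes three given points. By Theorem \ref{Thm-A}, a subsequence converges to a M\"obius transformation. After adjusting $A_j$, we may assume that $k_j=(f_j\circ A_j)^{-1}\to\id$ uniformly.

Regard $k_j$ as a mapping into $\IR^{n+1}$, and let $|\cdot|$ be the Hilbert--Schmidt norm. Then
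$$\int_{\IS^n}|Dk_j|^n\,d\sigma\le n^{n/2}K_j\int_{\IS^n}J_{k_j}\,d\sigma=K_j\int_{\IS^n}|D\id|^n\,d\sigma.$$
So $Dk_j\to D\id$ weakly in $L^n$, and strongly by uniform convexity. It follows that $J_{k_j}\to1$ in $L^1$, and hence $J_{k_j}^{1/2}\to1$ in $L^2$.

Thus $U_{f_j\circ A_j}z\to z$ for continuous $z$. Since these operators are isometries, the convergence holds for all $z$, uniformly on compact subsets of $\cH$. The values on $D$ of $\Phi$ and of its partial derivatives of order at most $3$ form a compact set. This is a contradiction.
\end{proof}

\begin{lem}\label{lem-close}
For every $\delta\in(0,\rho/4)$ there is $K>1$ such that each $K$-quasiconformal $f$ satisfies:
\begin{enumerate}
\item $\dist(U_f\Phi(x),\Sigma_0)<\delta$ for all $x\in\IB$, and so $U_f\cU_t\subset\cU_{t+\delta}$;
\item $\|\Pi_f-\Pi\|_{C^2(\cU_{\rho/2})}+\|N_f-N\|_{C^2(\cU_{\rho/2})}<\delta$.
\end{enumerate}
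\end{lem}
\begin{proof}
Let $K$ be given by Lemma \ref{lem-mob}, with $\delta_1<\delta$ to be chosen. Let $x=A'(0)$ with $A'\in\cM$. Applying that lemma to $A'^{-1}\circ f$, we find $A\in\cM$ such that $k=A'^{-1}\circ f\circ A$ satisfies
\begin{equation}\label{eq-k}
\|U_k\Phi-\Phi\|_{C^3(D)}<\delta_1.
\end{equation}
Evaluating at $0$ gives $\|\Phi(A(0))-U_f^{-1}\Phi(x)\|<\delta_1$. This is (1) for $f^{-1}$, and so (1) holds in general. In particular, $\Pi_f$ and $N_f$ are defined on $\cU_{\rho/2}$.

By \eqref{eq-cov}, $\Pi_f(U_{A'}z)=U_{A'}\Pi_k(z)$, and similarly for $N_f$. Since $A'$ is arbitrary, it is enough to estimate $\Pi_k-\Pi$ and $N_k-N$ on $\cO_{\rho/2}$.

For $z\in\cO_{\rho/2}$ we have $U_k^{-1}z\in\cO_\rho$. By Lemma \ref{lem-tube}(2), the points $q(z)=p(U_k^{-1}z)$ and $p(z)$ are the unique zeros in $D$ of
$$H_k(z,y)=\nabla_y\langle z,U_k\Phi(y)\rangle\quad\text{and}\quad H(z,y)=\nabla_y\langle z,\Phi(y)\rangle,$$
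respectively. On $\cO_{\rho/2}\times D$, both mappings have $y$-derivative at most $-\kappa I$ and $C^3$ norm at most $C$. By \eqref{eq-k}, their difference has $C^2$ norm at most $C\delta_1$. Therefore $|q-p|\le C\delta_1$. Differentiating the identities $H_k(z,q(z))=0$ and $H(z,p(z))=0$ twice, we get $\|q-p\|_{C^2(\cO_{\rho/2})}\le C\delta_1$.

Now $\Pi_k=(U_k\Phi)\circ q$, and $N_k$ is given by \eqref{eq-N} with $U_k\Phi$ and $q$ in place of $\Phi$ and $p$. Using \eqref{eq-k} again, we see that the left side of (2) is at most $C\delta_1$. It remains to take $\delta_1$ small.
\end{proof}

\section{An invariant family of kernels}\label{sec-4}

The goal of this section is Lemma \ref{lem-main}, which replaces $\Sigma_0$ by an invariant submanifold. We fix $\delta\in(0,\rho/4)$, to be taken small in terms of $n$, and the constant $K$ of Lemma \ref{lem-close}. We assume that $\Gamma$ is a closed $K$-quasiconformal group, with left Haar measure $\mu$.

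Since $\mu$ may be infinite, we need weights. By Lemma \ref{lem-tube}, the derivative of $p\colon\cU_\rho\to(\IB,g_h)$ is bounded. So there is $L=L(n)\ge1$ such that, for all $f\in\Gamma$,
\begin{equation}\label{eq-L}
F_f=p\circ U_f\circ\Phi\quad\text{is $L$-Lipschitz with respect to }d_h.
\end{equation}
Define
$$w(z)=\big(1-|p(z)|^2\big)^{L(n+1)}\qquad(z\in\cU_\rho).$$
For $A\in\cM$ and $a=A^{-1}(0)$,
$$1-|A(y)|^2=\frac{(1-|a|^2)(1-|y|^2)}{1-2\langle a,y\rangle+|a|^2|y|^2},$$
and the denominator is at least $\frac49$ on $D$. Hence all derivatives of $\log(1-|A(y)|^2)$ of positive order are bounded on $D$, independently of $A$. By Lemma \ref{lem-tube}(1) and (3), it follows that
\begin{equation}\label{eq-w}
\|D^jw\|\le Cw\quad\text{on }\cU_\rho\qquad(j\ge1).
\end{equation}

\begin{lem}\label{lem-int}
For every $z\in\cU_{\rho/2}$, the integral $W(z)=\int_\Gamma w(U_f^{-1}z)\,d\mu(f)$ is finite.
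\end{lem}
\begin{proof}
Join $z$ to $\one$ by a rectifiable path in $\cU_{\rho/2}$. Its image under $U_f^{-1}$ has the same length and lies in $\cU_\rho$. By \eqref{eq-w}, the quotient $w(U_f^{-1}z)/w(U_f^{-1}\one)$ is bounded in $f$. So we may assume $z=\one$. Put
$$a(f)=p(U_f^{-1}\one),\qquad b(f)=p(U_f\one).$$

\begin{claim}\label{cl-1}
$\int_\Gamma(1-|b(f)|^2)^{n+1}\,d\mu(f)<\infty$.
\end{claim}

Let $r_1=1/(4\sqrt\kappa)$, and for $y\in\IB$ let $E_y=\{f\in\Gamma:d_h(b(f),y)\le r_1\}$. If $f,k\in E_y$, then Lemma \ref{lem-close}(1) and \eqref{eq-kappa} give
$$\|U_f\one-U_k\one\|\le2\delta+2\sqrt\kappa\,r_1\le1.$$
Thus $E_y\subset f\Gamma_1$, and $\mu(E_y)\le\mu(\Gamma_1)<\infty$ by Lemma \ref{lem-compact}. The measure $(1-|y|^2)^{-n-1}dy$ is M\"obius invariant, so the ball $\{y:d_h(b,y)\le r_1\}$ has Lebesgue measure comparable to $(1-|b|^2)^{n+1}$. By Fubini's theorem, the integral in the claim is at most $C\int_\IB\mu(E_y)\,dy$, which is finite.
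\medskip

We have $F_f(0)=b(f)$. Also $F_f(a(f))\in D$, because
$$\|U_f\Phi(a(f))-\one\|=\|\Phi(a(f))-U_f^{-1}\one\|<\delta.$$
By \eqref{eq-L}, $d_h(0,b(f))\le L\,d_h(0,a(f))+1$. Since $1-|x|^2$ is comparable to $e^{-d_h(0,x)}$, we obtain
$$w(U_f^{-1}\one)=(1-|a(f)|^2)^{L(n+1)}\le C(1-|b(f)|^2)^{n+1}.$$
The lemma now follows from Claim \ref{cl-1}.
\end{proof}

\begin{lem}\label{lem-main}
If $\delta\le\delta_0(n)$, then there is a smooth mapping $\Psi\colon\IB\to\cU_{\rho/4}$ such that:
\begin{enumerate}
\item $p\circ\Psi=\id$;
\item $U_f\Psi(\IB)=\Psi(\IB)$ for all $f\in\Gamma$;
\item $\Psi-\Phi$ and its first two covariant derivatives with respect to $g_h$ are bounded by $C\delta$.
\end{enumerate}
\end{lem}
\begin{proof}
We first write down an equivariant equation, and then solve it. The open set $\cV=\bigcup_{f\in\Gamma}U_f\cU_{\rho/4}$ is invariant, and $\cU_{\rho/4}\subset\cV\subset\cU_{\rho/2}$. For $z\in\cV$, put
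$$\theta_f(z)=\frac{w(U_f^{-1}z)}{W(z)},\qquad R(z)=\int_\Gamma\theta_f(z)\Pi_f(z)\,d\mu(f),$$
$$Q(z)=\int_\Gamma\theta_f(z)N_f(z)\,d\mu(f).$$
The integrands are continuous in $f$; for $N_f$ this holds in operator norm by \eqref{eq-N}. Each derivative of $\Pi_f$ and $N_f$ is bounded uniformly in $f$. So \eqref{eq-w} and Lemma \ref{lem-int} allow us to differentiate under the integral sign any number of times. They also give
\begin{equation}\label{eq-theta}
\int_\Gamma\theta_f(z)\,d\mu(f)=1,\qquad\|D^j\theta_f\|\le C\theta_f.
\end{equation}
The left invariance of $\mu$ gives $\theta_{k\circ f}(U_kz)=\theta_f(z)$ for $k\in\Gamma$. Therefore
$$R(U_kz)=U_kR(z),\qquad Q(U_kz)=U_kQ(z)U_k^{-1}.$$
Since $R-\Pi=\int\theta_f(\Pi_f-\Pi)\,d\mu$, and likewise for $Q-N$, Lemma \ref{lem-close}(2) and \eqref{eq-theta} yield
\begin{equation}\label{eq-RQ}
\|R-\Pi\|_{C^2(\cV)}+\|Q-N\|_{C^2(\cV)}\le C\delta.
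\end{equation}

For small $\delta$, the self-adjoint operator $Q(z)$ has its spectrum within $\frac14$ of $\{0,1\}$. Its spectral projection
$$\widetilde N(z)=\frac1{2\pi i}\int_{|\lambda-1|=1/2}(\lambda-Q(z))^{-1}\,d\lambda$$
is smooth and equivariant. The same formula with $N$ in place of $Q$ returns $N$, so $\|\widetilde N-N\|_{C^2(\cV)}\le C\delta$. Define
$$G(z)=\widetilde N(z)\big(z-R(z)\big),\qquad\Sigma=\{z\in\cV:G(z)=0\}.$$
Then $\Sigma$ is invariant under $\Gamma$. The vector $z-\Pi(z)$ is normal to $\Sigma_0$ at $\Pi(z)$, so \eqref{eq-RQ} shows that
\begin{equation}\label{eq-e}
G(z)=z-\Pi(z)+e(z),\qquad\|e\|_{C^2(\cV)}\le C\delta.
\end{equation}

\begin{claim}
For each $x\in\IB$ there is exactly one $z\in\Sigma$ with $p(z)=x$.
\end{claim}

Write $N_x=N(\Phi(x))$, and consider the equation
\begin{equation}\label{eq-fix}
v=-N_x\,e(\Phi(x)+v),\qquad v\in\cH,\quad\|v\|\le\rho/8.
\end{equation}
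For small $\delta$ the right side is a contraction of this ball. So there is a unique solution $v(x)$, and $\|v(x)\|\le C\delta$.

Suppose $z\in\Sigma$ and $p(z)=x$. By \eqref{eq-e}, the normal vector $v=z-\Phi(x)$ equals $-e(z)$. Hence it solves \eqref{eq-fix}.

Conversely, let $z=\Phi(x)+v(x)$. Then $v(x)$ is normal, so $p(z)=x$ by Lemma \ref{lem-tube}(4). Equations \eqref{eq-e} and \eqref{eq-fix} give $N_xG(z)=0$. As $\widetilde N(z)G(z)=G(z)$, we get
$$\|G(z)\|=\|(\widetilde N(z)-N_x)G(z)\|\le C\delta\|G(z)\|.$$
Thus $G(z)=0$, and the claim is proved.
\medskip

Set $\Psi(x)=\Phi(x)+v(x)$. Then $\Psi(\IB)=\Sigma$, which gives (1) and (2). The implicit function theorem, applied to \eqref{eq-fix}, shows that $v$ is smooth. By \eqref{eq-cov}, the covariant derivatives of $\Phi$ and of $x\mapsto N_x$ are bounded on $\IB$. Differentiating \eqref{eq-fix} twice and using \eqref{eq-e}, we obtain (3).
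\end{proof}

\section{Boundary values and Lipschitz continuity}\label{sec-5}

Here we finish the proofs of the positive results. The boundary behavior of the extension comes from the following comparison with a Poisson integral.

\begin{lem}\label{lem-dom}
Suppose $f$ is quasiconformal on $\IS^n$, and $x,y\in\IB$ satisfy $\|\Phi(y)-U_f\Phi(x)\|\le\frac15$. Then for every $\zeta\in\IS^n$,
$$|y-\zeta|\le C\,P_h\big[\,|f-\zeta|\,\big](x).$$
\end{lem}
\begin{proof}
Let $E=\{\eta:|\eta-\zeta|\ge c|y-\zeta|\}$, with $c$ as in Lemma \ref{lem-spread}. The norms of $\Phi(y)$ and $U_f\Phi(x)$ in $L^2(E)$ are $\sigma_y(E)^{1/2}$ and $\sigma_x(f^{-1}E)^{1/2}$. Hence
$$\sigma_x(f^{-1}E)\ge\Big(\frac1{\sqrt2}-\frac15\Big)^2>\frac14.$$
On $f^{-1}E$ we have $|f-\zeta|\ge c|y-\zeta|$. Integrating with respect to $\sigma_x$ proves the lemma.
\end{proof}

\subsection*{Proof of Theorem \ref{thm-1}}
Replacing $\Gamma$ by its closure, we may assume that it is closed. Take $\delta$ small in terms of $n$ and $\varepsilon$, take $K$ from Lemma \ref{lem-close}, and take $\Psi$ from Lemma \ref{lem-main}. For $f\in\Gamma$, define
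$$\hat f=p\circ U_f\circ\Psi\colon\IB\to\IB.$$
By Lemma \ref{lem-main}(1) and (2),
\begin{equation}\label{eq-hat}
\Psi\circ\hat f=U_f\circ\Psi.
\end{equation}
Since $\Psi$ is injective, $f\mapsto\hat f$ is a homomorphism into the diffeomorphism group of $\IB$.

By \eqref{eq-hat} and Lemma \ref{lem-main}(3), $\|\Phi(\hat f(x))-U_f\Phi(x)\|\le C\delta\le\frac15$. So Lemma \ref{lem-dom} gives
\begin{equation}\label{eq-dom}
|\hat f(x)-f(\xi)|\le C\,P_h\big[\,|f-f(\xi)|\,\big](x)\qquad(x\in\IB,\ \xi\in\IS^n).
\end{equation}
The right side tends to $0$ as $x\to\xi$. Thus $\hat f$ extends continuously to $\overline\IB$ with boundary values $f$. The same holds for $f^{-1}$, so we have an extension of $\Gamma$.

Let $g=\kappa^{-1}\Psi^*\langle\cdot,\cdot\rangle$. By \eqref{eq-hat}, every $\hat f$ is an isometry of $g$. The metric induced by an immersion in $\cH$ depends smoothly on its first derivatives, and by the Gauss equation its curvature depends smoothly on its first two derivatives. By \eqref{eq-kappa} and Lemma \ref{lem-main}(3), $|g-g_h|_{g_h}\le C\delta$, and the sectional curvatures of $g$ are within $C\delta$ of $-1$. This proves (1), and (2) follows.

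Finally, if $f\in\Gamma\cap\cM$, then $\hat f=f\circ p\circ\Psi=f$ by Lemma \ref{lem-tube}(1). This is (3).\qed

\subsection*{Proof of Theorem \ref{thm-3}}
Write $x=|x|\xi$ with $\xi\in\IS^n$. By \eqref{eq-dom} and Lemma \ref{lem-moment},
\begin{equation}\label{eq-rad}
1-|\hat f(x)|\le|\hat f(x)-f(\xi)|\le C\omega(1-|x|).
\end{equation}
Hence Theorem \ref{thm-1}(2) gives
\begin{equation}\label{eq-grad}
\|D\hat f(x)\|\le2\,\frac{1-|\hat f(x)|^2}{1-|x|^2}\le C\,\frac{\omega(1-|x|)}{1-|x|}.
\end{equation}
Let $y=|y|\eta\in\IB$ and $t=|x-y|>0$. There are two cases.

If $t\le(1-|x|)/2$, then every point of the segment $[x,y]$ is at distance at least $t$ from $\IS^n$. By \eqref{eq-grad}, $\|D\hat f\|\le C\omega(t)/t$ on this segment, and the estimate follows.

Otherwise $1-|x|<2t$, $1-|y|<3t$ and $|\xi-\eta|<6t$. Then \eqref{eq-rad} gives
$$|\hat f(x)-\hat f(y)|\le C\omega(2t)+\omega(6t)+C\omega(3t)\le C\omega(t).$$
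The estimate extends to $\overline\IB$ by continuity.\qed

\subsection*{Proof of Corollary \ref{cor-1}}
The manifold $(\IB,g)$ is complete and simply connected, with curvature at most $-\frac12$. Since $f\mapsto\hat f(0)$ is continuous, the orbit of $0$ is bounded. By Cartan's theorem, all $\hat f$ fix a point $x_0$, and they act orthogonally on its tangent space. As $g$ is bi-Lipschitz to $g_h$, the Morse lemma shows that each $g$-geodesic ray from $x_0$ ends at a point of $\IS^n$, and that this defines a homeomorphism from the unit tangent sphere at $x_0$ onto $\IS^n$. This homeomorphism is equivariant, because each $\hat f$ is an isometry of $g$ and is continuous on $\overline\IB$.\qed

\section{An example}\label{sec-6}

In this section we construct the group in Theorem \ref{thm-2}. Manifolds are topological. We first recall four results.

\begin{Thm}[\cite{Ca} for $n\equiv1$, \cite{BDK} for $n\equiv0$]\label{Thm-B}
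If $n\ge5$ and $n\equiv0$ or $1\pmod4$, then there is a closed $n$-manifold which is homotopy equivalent to $\IR P^n\#\IR P^n$ and is not a nontrivial connected sum.
\end{Thm}

\begin{Thm}[\cite{Su1,TV1}]\label{Thm-C}
Every closed manifold of dimension $n\ge5$ has a Lipschitz structure. Two closed Lipschitz $n$-manifolds which are homeomorphic are bi-Lipschitz homeomorphic.
\end{Thm}

\begin{Thm}[Smith; see \cite{Bo}]\label{Thm-D}
The fixed set of a continuous involution of a sphere is a $\IZ_2$-cohomology manifold with the \v Cech $\IZ_2$-cohomology of a sphere. In particular, if it is disconnected, then it consists of two points.
\end{Thm}

\begin{Thm}[\cite{Si}, with \cite{KS} for the topological category]\label{Thm-E}
Let $Y$ be a one-ended manifold of dimension at least $6$ with compact boundary. Suppose that $\partial Y\hookrightarrow Y$ is a homotopy equivalence, and that the fundamental group of the end is stable and maps isomorphically onto $\pi_1(Y)$. Then $Y$ is homeomorphic to $\partial Y\times[0,\infty)$.
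\end{Thm}

We also use two standard consequences of high-dimensional topology, valid for $n\ge5$. First, a closed manifold homotopy equivalent to $\IS^{n-1}\times\IS^1$ is homeomorphic to it (cf. \cite{KL}). Second, an $h$-cobordism between closed $n$-manifolds with fundamental group $\IZ_2*\IZ_2$ is a product. This is the $s$-cobordism theorem \cite{KS}, since the Whitehead group vanishes \cite{St}.

We say that an extension has the {\it convergence property} if each sequence of its elements has a subsequence which either converges uniformly on $\overline\IB$ to a homeomorphism, or converges to a constant locally uniformly outside at most one point. A quasiconformal extension has this property: reflect it in $\IS^n$ and apply Theorem \ref{Thm-A} with $m=n+1$. Therefore Theorem \ref{thm-2} is contained in the following example. We identify $\IS^n$ with $\IR^n\cup\{\infty\}$, and write $a_-$ and $a_+$ for its points $0$ and $\infty$.

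\begin{examp}
Let $n\ge5$ and $n\equiv0$ or $1\pmod4$, and let $\gamma(x)=2x$. There is a quasiconformal involution $s$ of $\IS^n$ without fixed points such that:
\begin{enumerate}
\item $s\gamma s=\gamma^{-1}$, and $\Gamma=\langle s,\gamma\rangle$ is a discrete quasiconformal group isomorphic to $\IZ_2*\IZ_2$;
\item no extension of $\Gamma$ has the convergence property.
\end{enumerate}
\end{examp}

\begin{proof}
Let $M$ be the manifold of Theorem \ref{Thm-B}, with a Lipschitz structure. Write its deck group as $\Gamma=\langle s\rangle*\langle t\rangle$, where $s^2=t^2=1$, and put $\gamma=ts$. The double cover $M'$ corresponding to $\langle\gamma\rangle$ is homotopy equivalent to the corresponding cover of $\IR P^n\#\IR P^n$, which is $\IS^{n-1}\times\IS^1$. So $M'$ is homeomorphic to $(\IR^n\setminus\{0\})/\langle x\mapsto2x\rangle$. By Theorem \ref{Thm-C}, the homeomorphism may be taken bi-Lipschitz.

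Lifting it, we identify the universal cover of $M$ with $\IR^n\setminus\{0\}$. After interchanging $s$ and $t$ if necessary, $\gamma(x)=2x$. The involution $s$ is locally bi-Lipschitz, has no fixed point, and satisfies $s(2x)=s(x)/2$. Its dilatation is bounded on $\{1\le|x|\le2\}$, and hence everywhere. It extends to a homeomorphism of $\IS^n$ interchanging $a_-$ and $a_+$, which is quasiconformal because points are removable. Every element of $\Gamma$ is $\gamma^k$ or $\gamma^ks$, so (1) holds. Note that $t=\gamma s$ has no fixed point on $\IS^n$ either.

To prove (2), suppose that an extension with the convergence property exists. We drop the hats, and put $X=\overline\IB\setminus\{a_-,a_+\}$. This is a contractible manifold, and $\partial X/\Gamma=M$.

\begin{claim}\label{cl-proper}
$\Gamma$ acts properly on $X$ with compact quotient.
\end{claim}

As $k\to+\infty$, $\gamma^k$ tends to $a_+$ on $\IS^n\setminus\{a_-\}$ and fixes $a_-$. By the convergence property, $\gamma^k\to a_+$ locally uniformly on $\overline\IB\setminus\{a_-\}$. Likewise $\gamma^{-k}\to a_-$ locally uniformly on $\overline\IB\setminus\{a_+\}$. So $\langle\gamma\rangle$ acts properly on $X$, and hence so does $\Gamma$. Let $O$ be an open neighborhood of $a_-$ in $\overline\IB$ with $a_+\notin\overline O$. Every orbit in $X$ meets $\overline O\setminus\gamma^{-1}(O)$, which is a compact subset of $X$. This proves the claim.

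\begin{claim}\label{cl-cone}
The involution $s$ has exactly one fixed point $p_s$ in $\overline\IB$. This point has arbitrarily small $s$-invariant neighborhoods $D_s$ which are closed balls with bicollared boundary. The same holds for $t$.
\end{claim}

The fixed set of $s$ is nonempty by Brouwer's theorem, and it lies in $\IB$. Doubling $\overline\IB$ gives an involution of $\IS^{n+1}$ whose fixed set consists of two disjoint copies of it. By Theorem \ref{Thm-D}, it is a single point $p_s$.

Consider $Y=(\overline\IB\setminus\{p_s\})/\langle s\rangle$. The inclusion $\partial Y\hookrightarrow Y$ is a homotopy equivalence, as one sees on the universal covers. Choose connected invariant open neighborhoods $V_1\supset V_2\supset\cdots$ shrinking to $p_s$, with a Euclidean ball about $p_s$ between any two consecutive ones. Each map $\pi_1(V_{j+1}\setminus\{p_s\})\to\pi_1(V_j\setminus\{p_s\})$ is trivial. The exact sequences
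$$1\to\pi_1(V_j\setminus\{p_s\})\to\pi_1\big((V_j\setminus\{p_s\})/\langle s\rangle\big)\to\IZ_2\to1$$
then show that the fundamental group of the end of $Y$ is stable and maps isomorphically onto $\pi_1(Y)=\IZ_2$. By Theorem \ref{Thm-E}, $Y\cong\partial Y\times[0,\infty)$. The preimage of $\partial Y\times[T,\infty)$, together with $p_s$, is a cone over $\IS^n$. For large $T$ it is the required $D_s$.
\medskip

Every nontrivial finite subgroup of $\Gamma$ is conjugate to exactly one of $\langle s\rangle$ and $\langle t\rangle$. So $\Gamma$ acts freely on $X$ outside the two distinct orbits of $p_s$ and $p_t$. By Claims \ref{cl-proper} and \ref{cl-cone}, we may choose $D_s,D_t\subset\IB$ so small that their translates, indexed by $\Gamma/\langle s\rangle$ and $\Gamma/\langle t\rangle$, are pairwise disjoint.

Let $X_0$ be obtained from $X$ by removing the interiors of these translates. Then $X_0/\Gamma$ is a compact connected $(n+1)$-manifold with boundary $M\sqcup P_s\sqcup P_t$, where $P_s=\partial D_s/\langle s\rangle$ and $P_t=\partial D_t/\langle t\rangle$ have fundamental group $\IZ_2$.

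Take a path in $X_0$ from $\partial D_s$ to $\partial D_t$. By general position, its projection is homotopic to a locally flat arc from $P_s$ to $P_t$ with a tubular neighborhood disjoint from $M$. Let $\Lambda\subset\IB$ be the union of all lifts of this tube and all translates of $D_s$ and $D_t$. The balls and tubes are joined in the pattern of the Bass--Serre tree of $\langle s\rangle*\langle t\rangle$, which is a line. Hence $\Lambda$ is contractible, $\partial\Lambda$ is simply connected, and $\partial\Lambda/\Gamma$ is a connected sum $P_s\#P_t$.

\begin{claim}\label{cl-h}
Let $\widetilde Z=X\setminus\operatorname{int}\Lambda$. Then $Z=\widetilde Z/\Gamma$ is an $h$-cobordism between $M$ and $P_s\#P_t$.
\end{claim}

The spaces $X$, $\Lambda$ and $\partial\Lambda$ are simply connected, so $\widetilde Z$ is simply connected by van Kampen's theorem. It is therefore the universal cover of the compact manifold $Z$. Since $\partial X$ and $\partial\Lambda$ are simply connected, both boundary components of $Z$ have the same fundamental group as $Z$. By excision,
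$$H_*(\widetilde Z,\partial\Lambda)=H_*(X,\Lambda)=0.$$
So $\partial\Lambda/\Gamma\hookrightarrow Z$ is a homotopy equivalence. Poincar\'e--Lefschetz duality with coefficients in $\IZ\Gamma$ now gives $H_*(\widetilde Z,\partial X)=0$. Hence $M\hookrightarrow Z$ is a homotopy equivalence as well, and the claim holds.
\medskip

By Claim \ref{cl-h} and the $s$-cobordism theorem, $M$ is homeomorphic to $P_s\#P_t$. This contradicts the choice of $M$, and (2) is proved.
\end{proof}

\end{document}
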